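# Strong cosmic censorship for the Einstein–Vlasov system in 2+1 dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strong cosmic censorship is proved for the Einstein–Vlasov system in 2+1 dimensions with a closed Cauchy surface: for an open and dense set of smooth non-vacuum data the maximal globally hyperbolic development has no $C^2$ extension. No symmetry, smallness or sign of the mean curvature is assumed, and the topology of the surface is arbitrary.

## 1 Introduction

Collisionless matter is a natural model in which to study the singularities of general relativity, because it develops none of its own on a smooth background. A central question is whether the Cauchy problem determines all of spacetime. The strong cosmic censorship conjecture asserts that for generic data it does.

We consider particles of unit mass in a three-dimensional spacetime $(M,g)$. Their density $f(x,p)\ge0$ is a function on the future unit timelike vectors. The *Einstein–Vlasov system* requires that $f$ be constant along the geodesic flow and that

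$$\mathrm{Ric}-\tfrac12Rg=T,\qquad T(X,Y)=\int f\,g(p,X)\,g(p,Y)\,d\omega .\tag{1}$$

Here $d\omega=dp^1dp^2/p^0$ in any orthonormal frame, and $8\pi G=c=1$. Initial data on a surface $\Sigma$ consist of a metric $h$, a second fundamental form $k$ and a density $f_0$, subject to the constraints

$$K_h+\det k=T(n,n),\qquad \operatorname{div}k-d\operatorname{tr}k=T(n,\cdot).\tag{2}$$

In these equations $K_h$ is the Gauss curvature and $n$ the future unit normal. Smooth data with compact momentum support have a unique maximal globally hyperbolic development, into which every other development embeds [8, 9, 23]. It is also the maximal development of the data on each of its Cauchy surfaces.

For large cosmological data in 3+1 dimensions, strong cosmic censorship is known in certain symmetry classes. We mention Gowdy spacetimes [10, 22] and the surface-symmetric and $T^2$-symmetric Einstein–Vlasov solutions of Dafermos and Rendall [12]. Without symmetry there are results for quiescent singularities, such as [24]. In 2+1 dimensions Urban [26] treats data close to FLRW, with a scalar field added to the Vlasov matter, and Fajman [13] proves future stability for small Vlasov data. Vacuum solutions in this dimension are flat and well understood [3, 21]. They can be extendible, as $-d\tau^2+\tau^2dx^2+dy^2$ on a torus shows. We know of no earlier proof of the conjecture for an Einstein–matter system with unrestricted data.

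Our starting point is Seehafer's treatment [25] of the Vlasov–Darwin system, which builds on Bardos and Degond [5]. There the matter determines the field instantaneously. A free streaming condition on the field bounds the sources, and these bounds return a better estimate for the field. The density is estimated by using the initial position of a particle, instead of its momentum, as the variable of integration. In three dimensions $T$ determines the full curvature tensor, and both devices carry over. The first gives a quantitative existence time near a singularity. The second gives a *lower* bound for the density.

Several other ideas are borrowed. Hessian comparison under a sign condition on the curvature is developed in [1, 2], and the same sign condition is applied to cosmology in [14]. Our curvature flow modifies the harmonic mean curvature flow of [4]. A flow is combined with the Gauss–Bonnet theorem in [11]. The product of mean curvature and volume is a monotone quantity in Lott's work on vacuum singularities [20]. That a flux of particles can rule out a Cauchy horizon is the strategy of [12].

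Section 2 states the theorem and the propositions from which it follows. They are proved in Sections 3–6. Section 7 proves inextendibility and Section 8 genericity. The Appendix contains a continuation criterion.

## 2 Results

Fix a closed connected surface $\Sigma$ with Euler characteristic $\chi$. Let $\mathcal D$ be the set of smooth solutions $(h,k,f_0)$ of (2) with $f_0\ge0$ compactly supported and $f_0\not\equiv0$. We regard $f_0$ as a function of position and spatial momentum. Convergence in $\mathcal D$ means $C^\infty$ convergence with supports in a common compact set. Put

$$\mathcal G:=\{(h,k,f_0)\in\mathcal D: f_0(y,0)>0\text{ for all }y\in\Sigma\}.$$

**Theorem 2.1.** *The set $\mathcal G$ is open and dense in $\mathcal D$. The maximal development $(M,g)$ of a datum in $\mathcal G$ is not isometric to a proper open subset of a connected Lorentzian 3-manifold with $C^2$ metric.*

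Below, $M$ is the maximal development of a datum in $\mathcal D$, and Cauchy surfaces are smooth and spacelike. On a Cauchy surface $S$ we write $k(X,Y)=g(D_Xn,Y)$, with eigenvalues $\kappa_1\le\kappa_2$ and trace $H$. We denote its area by $|S|$, the volume of its future by $V(S)$, and its energy by $E(S)=\int_ST(n,n)$.

Let $(n,e_1,e_2)$ be an orthonormal frame and $\mathcal R=R(\cdot,n)n$ the tidal operator. In three dimensions (1) gives $g(\mathcal Re_1,e_1)=T(e_2,e_2)$. Hence

$$\mathcal R\ge0,\qquad 0\le \mathrm{Ric}(n,n)=\int f\,|p|^2\,d\omega\le T(n,n),\tag{3}$$

where $|p|$ is the length of the spatial momentum. By (2) and the Gauss–Bonnet theorem,

$$\int_S\det k=E(S)-2\pi\chi.\tag{4}$$

If a surface moves with velocity $Nn$, its area element and shape operator change at the rates

$$(dA)'=NH\,dA,\qquad k'=\nabla^2N-N(k^2+\mathcal R).\tag{5}$$

Let $\ell_*$ be the supremum of the lengths of future causal curves starting on $\Sigma$.

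**Proposition 2.2.** *If $\ell_*=\infty$, then $M$ is future timelike geodesically complete.*

**In the remaining propositions we assume $\ell_*<\infty$.** The first one concerns the source terms.

**Proposition 2.3.** *(a) There is $C$ with the following property. If $0<\delta\le1$ and $S\subset I^+(\Sigma)$ is a Cauchy surface with $k\ge-1/\delta$, then $-g(p,n)\le C/\delta$ on the support of $f$ over $S$.*

*(b) If the datum lies in $\mathcal G$ and $\Sigma_1\subset I^+(\Sigma)$ is a Cauchy surface, then $\int f\,d\omega$ has a positive lower bound on $I^+(\Sigma_1)$.*

**Definition 2.4.** A Cauchy surface $S$ has a *slab of height* $\tau$ if its normal exponential map embeds $[0,\tau]\times S$ in $M$. The metric is then $-d\theta^2+h_\theta$. The slab satisfies a *free streaming condition* with parameter $a$ if $k\ge-2a$ on all level sets of $\theta$.

A bootstrap on this condition yields the next result.

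**Proposition 2.5.** *There is $c>0$ such that every $S$ as in Proposition 2.3(a) has a slab of height $c\delta^{3/2}$.*

Fix $b\ge1$ with $|\kappa_i|\le b$ on $\Sigma$, and let $t_0=4b$. For $t\ge t_0$ put

$$J_t(S)=|S|-tV(S),\qquad D_t(k)=(\kappa_1+t/2)_+(\kappa_2+t/2)_+ .$$

Let $J_t^*$ be the supremum of $J_t$ over the Cauchy surfaces in $I^+(\Sigma)$ with $H\ge-t$.

**Proposition 2.6.** *For $t\ge t_0$ there is $C_t$ such that for every $0<\delta\le1/(2t)$ some Cauchy surface $O\subset I^+(\Sigma)$ satisfies*

$$k>-2/\delta,\qquad H>-t,\qquad J_t(O)\ge J_t^*-C_t\delta^2,\qquad \int_OD_t(k)\le\delta .$$

The decisive point is that the defect $\delta^2$ is much smaller than the height $\delta^{3/2}$. An obstacle suitably placed in the slab of $O$ therefore exerts almost no force on a surface that maximizes $J_t$ below it. Such surfaces have almost constant mean curvature, and a monotonicity formula for them gives the last proposition.

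**Proposition 2.7.** *The infimum of $|S|\,E(S)$ over all Cauchy surfaces $S\subset I^+(\Sigma)$ is zero.*

On the other hand, we shall see that an extension of $M$, together with Proposition 2.3(b), bounds $|S|\,E(S)$ from below.

## 3 Bounds for the source terms

A *target* is either a point, in which case we set $\delta=0$, or a Cauchy surface with $k\ge-1/\delta$. Let $d(x)$ be the maximal length of a future causal curve from $x$ to the target, and zero if there is none. By global hyperbolicity $d$ is continuous, and where positive it is realized by a timelike geodesic. Put $w=\frac12(d+\delta)^2$.

**Lemma 3.1.** *Let $d(x)>0$ and let $Z$ be the initial unit tangent of a maximizing geodesic from $x$. Near $x$ there is a smooth $\bar w\le w$ such that, at $x$,*

$$\bar w=w,\qquad d\bar w=(d+\delta)\,g(Z,\cdot),\qquad D^2\bar w\ge-g .$$

*In particular $w$ is convex along timelike geodesics in $\{d>0\}$.*

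*Proof.* Let $\gamma\colon[0,\ell]\to M$ be the geodesic. Write $X\in T_xM$ as $X^\perp+\xi Z$, transport $X^\perp$ in parallel, and set

$$Y(s)=\frac{\ell+\delta-s}{\ell+\delta}X^\perp+\xi\Big(1-\frac s\ell\Big)\gamma' .$$

The vector $Y(\ell)$ is tangent to the target. So there is a smooth family of timelike curves from $\exp_xX$ to the target with these variation fields. Their lengths satisfy $L(X)\le d(\exp_xX)$. The first variation is $g(Z,X)$. By (3) the second variation is

$$\int_0^\ell\Big(g(\mathcal RY^\perp,Y^\perp)-|(Y^\perp)'|^2\Big)ds+k(Y(\ell),Y(\ell))\ge-\frac{|X^\perp|^2}{\ell+\delta},$$

the boundary term being absent for a point. Take $\bar w(\exp_xX)=\frac12(L(X)+\delta)^2$. Then

$$D^2\bar w(X,X)\ge g(Z,X)^2-|X^\perp|^2=-g(X,X).$$

Finally, a continuous function of one variable is convex if at each point it has a lower support function with nonnegative second derivative. $\square$

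Suppose the target is a point $z\in I^+(\Sigma)$, and let $U=\max_\Sigma d$. At $y\in\Sigma$ with $d(y)>0$ write $Z=\nu n+Z^T$ and $\sigma=d\,|Z^T|$, so that $\sigma\le d\,\nu\le\sigma+d$. The restriction of $\bar w$ to $\Sigma$ satisfies at $y$

$$|\nabla\bar w|=\sigma,\qquad \nabla^2\bar w\ge-(1+b\,d\,\nu)h.\tag{6}$$

Let $\eta$ be the height of a fixed Gaussian collar in the past of $\Sigma$. On its lower boundary $d\le U+\eta$. Convexity along the normal geodesic through $y$ gives

$$d\,\nu\le(U+\eta)^2/(2\eta).\tag{7}$$

We also need a remark on Jacobians. Consider unit speed timelike geodesics that issue from a point or normally from a surface. Let $j(s)$ be the area spanned by the corresponding orthogonal Jacobi fields. As long as a geodesic maximizes, $j>0$ in its interior, and $\sqrt j$ is concave by (3) and Raychaudhuri's equation. The map that sends a geodesic to its intersection with a Cauchy surface has Jacobian at most $j$. Indeed, its differential differs from the Jacobi field by a multiple of the timelike tangent, and this can only decrease the norm.

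Every point of $I^+(\Sigma)$ lies on a maximizing normal geodesic from $\Sigma$. So if $\ell_*<\infty$,

$$|S|+V(S)\le C\quad\text{for all Cauchy surfaces }S\subset I^+(\Sigma).\tag{8}$$

**Lemma 3.2.** *Let $\ell_*<\infty$. If $H\ge-t$ on a Cauchy surface $S$, then $J_t(S')\le J_t(S)$ for every Cauchy surface $S'\subset J^-(S)$.*

*Proof.* The maximizing past normal geodesics from $S$ cover $S'$. Along them $j'\le tj$, so $j(\ell)\le1+t\int_0^\ell j$. Their interiors are disjoint. Integration over their initial points gives $|S'|\le|S|+t(V(S')-V(S))$. $\square$

*Proof of Proposition 2.2.* Choose a point target with $U\ge1$ large. By (7), $\sigma\le C_1U^2$. Put $\lambda=\max(4C_1,2b)$, and let $Q$ be the supremum of $\sigma+\lambda w$ over all pairs $(y,Z)$ as above. Since $Q\ge\lambda U^2/2$, only pairs with $w\ge U^2/4$ compete. These form a compact set, so $Q$ is attained.

Let $\zeta=Q-\lambda w$. Along a unit speed curve in $\Sigma\cap\{d>0\}$, the upper left Dini derivative of $w$ is at most $\sigma\le\zeta$. Therefore

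$$e^{\lambda s}\zeta\ \text{ is nondecreasing along such a curve.}\tag{9}$$

At a maximizing pair $\zeta=\sigma$. If $\sigma>0$ there, follow the geodesic of $\Sigma$ in the direction $Z^T$. By (6) and (9),

$$\sigma s-\tfrac12\big(1+b(\sigma+U)\big)s^2+O(s^3)\le w(s)-w(0)\le\frac\sigma\lambda(1-e^{-\lambda s}).$$

Thus $\lambda\sigma\le1+b(\sigma+U)$, and $\sigma\le1+U$. It follows that $\zeta\le1+U$ at a maximum point of $w|_\Sigma$.

By (9), $\zeta\le CU$ along minimizing geodesics of $\Sigma$ from that point, as long as $d>0$. But $\zeta\ge\lambda U^2/2$ where $d=0$. For large $U$ we conclude that on all of $\Sigma$

$$w\ge U^2/2-CU,\qquad d\,\nu\le\zeta+U\le CU .$$

Let $\gamma$ be an inextendible unit timelike geodesic with $\gamma(0)\in\Sigma$ and initial energy $p^0$. It leaves the compact set $J^+(\Sigma)\cap J^-(z)$, so $w\circ\gamma$ reaches zero. Until then this function is convex, with initial slope at least $-2d\,\nu\,p^0\ge-CUp^0$. Hence $\gamma$ is defined at least up to the time $(U/2-C)/(Cp^0)$. Now let $U\to\infty$. $\square$

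*Proof of Proposition 2.3.* (a) Take $S$ as the target. Let $\gamma$ be a particle trajectory with $\gamma(0)\in\Sigma$, $\gamma(s_1)\in S$ and energy $p^0$ on $S$. Since $f_0$ has compact support, there is a uniform $\eta'>0$ such that $\gamma(-\eta')$ exists and lies in a fixed compact set. There $w\le C$, because $\ell_*<\infty$. As $s\uparrow s_1$ we have $d(\gamma(s))\ge p^0(s_1-s)+o(s_1-s)$. Convexity of $w\circ\gamma$ now gives

$$\delta p^0\le\frac{w(\gamma(-\eta'))-w(\gamma(s_1))}{s_1+\eta'}\le\frac C{\eta'} .$$

(b) Take $z\in I^+(\Sigma_1)$ as the target. Then $c\le U\le\ell_*$, where all constants are independent of $z$. By (6) and (7) there is $L$ such that $w+Ls^2/2$ is convex along unit geodesics of $\Sigma$. Where $w=0$, the zero function serves as support.

Let $y_0$ be a maximum point of $w|_\Sigma$. At distance $\varrho$ from $y_0$ this semiconvexity implies

$$w(y_0)-w(y)\le L\varrho^2/2,\qquad \sigma^2\le2L\big(w(y_0)-w(y)\big)\le L^2\varrho^2 .$$

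On a small closed disc $B$ of fixed radius around $y_0$ we therefore have $d\ge c/2$, and $|Z^T|$ is so small that $f_0(y,Z^T)\ge c'>0$.

Let $\mathcal P$ be the compact set of tangents at $z$ of the maximizing geodesics from $B$. Let $\Psi(p)\in\Sigma$ be the initial position of the particle that reaches $z$ with momentum $p$. Then $\Psi(\mathcal P)=B$. On $\mathcal P$ the Jacobian of $\Psi$ with respect to $d\omega$ is at most $j\le\ell_*^2$. Changing variables, we obtain

$$\int f(z,p)\,d\omega\ge c'\omega(\mathcal P)\ge c'|B|/\ell_*^2 .\qquad\square$$

## 4 Bounds for the field

*Proof of Proposition 2.5.* Put $a=\delta^{-3/2}$, so that $k\ge-a$ on $S$. Consider a slab of height at most $1/(2a)$ that satisfies the free streaming condition with parameter $a$. Along a particle trajectory

$$\frac d{d\theta}|p|^2=-2k(p,p)\le4a|p|^2 .$$

With Proposition 2.3(a) this gives $|p|\le C/\delta$ on the support of $f$. Since $f\le\|f_0\|_\infty$, (3) yields

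$$0\le\mathcal R\le\|f_0\|_\infty\int_{|p|\le C/\delta}|p|\,dp\le C\delta^{-3}=Ca^2 .$$

In a parallel frame along a normal geodesic, (5) reads $k'=-k^2-\mathcal R$. So $k$ is nonincreasing, and $\kappa_1'\ge-(4+C)a^2$ almost everywhere on $\{\kappa_1\le-a\}$. Consequently

$$\kappa_1\ge-a-(4+C)a^2\theta\ge-\tfrac32a\qquad\text{for }\theta\le c/a,\quad c=\frac1{2(4+C)} .$$

This improves the free streaming condition. By continuity, $k$ is bounded as long as the slab exists and $\theta\le c/a$. By Lemma A.1 the supremum of the heights of the slabs of $S$ exceeds $c/a$. $\square$

## 5 Almost maximizing surfaces

*Proof of Proposition 2.6.* Choose a Cauchy surface in $I^+(\Sigma)$ with $H\ge-t$ and $J_t>J^*_t-\delta^2$. After a small normal shift to the past we may assume $H>-t$, by (5). Choose $s_0\in(0,\delta/2)$ such that $k>-1/s_0$ on it.

For $s\in[s_0,\delta]$ put $a=1/s\ge2t$ and $m=H+t$. Fix $\Lambda\ge6/s_0$. Starting at $s=s_0$, we move the surface with normal speed

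$$N=\Lambda F-1,\qquad F=\Big(\frac1{\kappa_1+a}+\frac1{\kappa_2+a}+\frac1m\Big)^{-1},\tag{10}$$

within the class $k>-a$, $m>0$.

*Step 1: the speed.* We have $F=1/\operatorname{tr}\mathsf C^{-1}$ for the positive block matrix $\mathsf C=\operatorname{diag}(k+a,m)$. Since

$$1/\operatorname{tr}\mathsf C^{-1}=\min\{\operatorname{tr}(Y^T\mathsf CY):\operatorname{tr}Y=1\},$$

$F$ is a smooth concave function of $k$. Its derivative $\dot F$ has the eigenvalues $F^2((\kappa_i+a)^{-2}+m^{-2})\in(0,1]$. The partial derivatives with respect to $a$ and $t$ are

$$F_a=F^2\sum_i(\kappa_i+a)^{-2},\qquad F_t=F^2m^{-2}.$$

The three numbers $F/(\kappa_i+a)$, $F/m$ add up to one, so $F_a+F_t\ge1/3$. By homogeneity,

$$\dot F\cdot k=F-aF_a-tF_t\le F-\tfrac13.\tag{11}$$

Write $M=\mathbb R\times\Sigma$ by means of a smooth Cauchy temporal function $\tau$ [7]. Cauchy surfaces are then the spacelike graphs over $\Sigma$, and (10) is a scalar parabolic equation. Let $S_s$ be its solution on a maximal interval. From (5),

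$$\partial_sF=\Lambda\dot F\cdot\nabla^2F-N\dot F\cdot(k^2+\mathcal R)-a^2F_a.\tag{12}$$

The maximum principle gives $N\le N_0$ for a constant $N_0>0$.

The surfaces cannot reach $\Sigma$. At a first contact we would have $N\le0$, but also $k\ge-t/4$, hence $F\ge t/4\ge1$ and $N>0$.

*Step 2: existence up to $s=\delta$.* Suppose the solution exists on $[s_0,s_*)$ with $s_*\le\delta$. By Proposition 2.5 all $S_s$ have slabs of a common height $\varepsilon_0$. Choose $s_1$ with $N_0(s_*-s_1)<\varepsilon_0$. The maximal height of $S_s$ in the slab of $S_{s_1}$ grows at a rate at most $N_0$. So all $S_s$ lie in a compact subset of $M$. In this step constants may depend on that set, on $s_0$ and on $\Lambda$.

On $S_s$ we have $\nabla^2\tau=D^2\tau+n(\tau)k\ge-C(1+|\nabla\tau|^2)$. For $L>2C$, differentiation in the direction $\nabla\tau$ shows that $\nabla\tau=0$ at a maximum of $\log(1+|\nabla\tau|^2)+L\tau$. Hence the surfaces are uniformly spacelike.

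Simons' identity now takes the form

$$\Delta k=\nabla^2H+|k|^2k-Hk^2+O(1+|k|).$$

By concavity $\Delta F\le\dot F\cdot\Delta k$. With (5) and (11) we find, wherever $H>0$,

$$\partial_sH\le\Lambda\dot F\cdot\nabla^2H+(1-\Lambda/3)|k|^2+C(1+|k|).$$

Thus $H$ is bounded, and so is $k$. Moreover,

$$\dot F\cdot k^2-a^2F_a\ge F^2\sum_i\frac{\kappa_i-a}{\kappa_i+a}\ge-2aF .$$

Hence (12) gives $\partial_sF\ge\Lambda\dot F\cdot\nabla^2F-CF$, and $F$ has a positive lower bound.

The curvatures therefore stay in a compact subset of the domain of $F$. The equation is uniformly parabolic and concave in the second derivatives. The Evans–Krylov and Schauder estimates [19] bound all derivatives of the graphs (compare [17, Chapter 2]). So the flow extends smoothly to $s_*$, and beyond $s_*$ if $s_*<\delta$.

*Step 3: the change of $J_t$.* We claim that

$$m+2s(\det k-t^2)\le\tfrac12\Lambda Fm.\tag{13}$$

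There are three cases.

- If $m\le\kappa_1+a$, then $F\ge m/3$ and $\det k\le H^2/4\le(m^2+t^2)/4$. The left side is at most $m+\frac12sm^2-\frac32st^2\le m^2/s_0$, which suffices.
- If $\kappa_1\le-a/2$, then $\kappa_2=m-t-\kappa_1\ge m$. So $2s\det k\le-m$, and the left side is negative.
- Otherwise $F\ge(\kappa_1+a)/3$ and $\kappa_1+a\ge1$. Also $\det k\le\kappa_1m$ if $\kappa_1>0$, and $\det k\le t^2/4$ if $\kappa_1\le0$. The left side is at most $2(\kappa_1+a)m$, which suffices because $\Lambda\ge12$.

By (13), (4) and (8),

$$\frac d{ds}J_t(S_s)=\int Nm\ge\frac\Lambda2\int Fm+2s\int(\det k-t^2)\ge\frac\Lambda2\int Fm-C_ts,$$

where $C_t$ is independent of $\delta$, $s_0$ and $\Lambda$. After enlarging $C_t$, this gives $J_t(S_s)\ge J_t^*-C_t\delta^2$ for all $s$. Since $J_t(S_s)\le J_t^*$, it also gives some $s\in[\delta/2,\delta]$ with $\int Fm\le C_t/\Lambda$.

Finally, suppose both numbers $x_i=\kappa_i+t/2$ are positive. Then $m=x_1+x_2$ and

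$$\frac1F\le\frac1{x_1}+\frac1{x_2}+\frac1m\le\frac{5m}{4x_1x_2}.$$

So $D_t(k)\le\frac54Fm$ everywhere. For large $\Lambda$ the surface $O=S_s$ has all the required properties. $\square$

## 6 Decay of area times energy

We use the following existence theorem [15, 16], written in our sign convention. *Let $S^-$ and $S^+\subset I^+(S^-)$ be compact Cauchy surfaces, and let $\mathcal H$ be a smooth function on the region between them. If $H>\mathcal H$ on $S^-$ and $H<\mathcal H$ on $S^+$, then this region contains a Cauchy surface with $H=\mathcal H$.*

*Proof of Proposition 2.7.* Fix $t_1>t_0$ and a small $\delta$, and take $O$ from Proposition 2.6 with $t=t_1$. It has a slab of height $2\varepsilon$, where $\varepsilon=c\delta^{3/2}$. Denote the level sets of its Gaussian coordinate by $O_\theta$. Extend $\theta$ to a smooth function with timelike gradient on the compact region between $\Sigma$ and $O_{2\varepsilon}$, negative in the past of $O$.

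Let $\beta(x)=e^{x-1/x}$ for $x>0$ and $\beta(x)=0$ otherwise. For $t\in[t_0,t_1]$, $r\in[0,\varepsilon]$ and small $\lambda>0$ we consider the equation

$$H=-t+\psi,\qquad \psi=\beta\Big(\frac{\theta-r}\lambda\Big).\tag{14}$$

Note that $0\le\psi\le\lambda\,\partial_\theta\psi$. In Steps 1–4, $C$ may depend on $t_1$ and $O$, but not on $\lambda$, $r$ or $t$.

*Step 1: solutions of (14).* Let $S$ be a solution in this region. If $\theta|_S$ has a positive maximum, then $H$ at that point is at most the mean curvature of the level set. Hence $\psi\le C$ and $|H|\le C$ on $S$.

For the gradient we follow Bartnik [6]. Let $Z=-\alpha D\theta$ be the future unit normal of the level sets, and $\nu=-g(n,Z)$. The identities of [6, Section 2] give on $S$

$$\alpha^2|\nabla\theta|^2=\nu^2-1,\qquad|\Delta\theta|+|\nabla\nu-\alpha k\nabla\theta|\le C\nu^2,$$

$$\Delta\nu\ge\nu|k|^2+\alpha\langle\nabla H,\nabla\theta\rangle-C\nu^2|k|-C\nu^3 .$$

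The term containing $\nabla H$ is nonnegative by (14).

Suppose $\nu e^{L\theta}$ is maximal at a point where $\nu\ge2$, and put $e=\nabla\theta/|\nabla\theta|$. The first derivative test gives $|k(e,e)|\ge(L/\alpha-C)\nu$. Since $H$ is bounded, $|k|^2\ge2(L/\alpha-C)^2\nu^2$ for large $L$. The second derivative test gives

$$\tfrac34|k|^2-C\nu^2\le\Delta\nu/\nu\le(L^2/\alpha^2+CL)\nu^2 .$$

These inequalities are incompatible for large $L$. Hence $\nu\le C$. Elliptic regularity [18, Theorems 12.4 and 9.11] bounds the graph of $S$ in $W^{2,4}$ uniformly in $\lambda$. For fixed $\lambda$, all its derivatives are bounded.

For $\lambda\le1/t_1$, the linearized operator $-\Delta+|k|^2+\mathrm{Ric}(n,n)+n(\psi)$ has potential at least

$$\tfrac12(t-\psi)^2+\psi/\lambda\ge t^2/2,\tag{15}$$

so it is invertible. For small $\lambda$ the surfaces $\Sigma$ and $O_{2\varepsilon}$ are strict barriers, which no solution between them can touch. Any solution can therefore be continued smoothly in $r$ and in $t$ over the whole parameter range.

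For $(t,r)=(t_1,0)$ the surface $O$ is also a lower barrier. We start from a solution between $O$ and $O_{2\varepsilon}$.

*Step 2: choice of $r$.* Keep $t=t_1$ and denote the solutions by $S(r)$. Put

$$\mu=\int_{S(r)}\psi,\qquad \Pi=\int_{I^-(S(r))}\psi\,dV,\qquad I=\int_{I^-(S(r))}\partial_\theta\psi\,dV .$$

The divergence theorem for $\psi Z$ gives $\int_{S(r)}\psi\nu=(1+O(\lambda))I$. For small $\lambda$ it follows that $\mu\le2I$ and $\Pi\le\lambda I\le C\lambda$.

Equation (14) says that $S(r)$ is a critical point of $J_{t_1}-\Pi$, so $\frac d{dr}(J_{t_1}-\Pi)=I$. By Lemma 3.2, $J_{t_1}(S(0))\ge J_{t_1}(O)$, while $J_{t_1}(S(\varepsilon))\le J^*_{t_1}$. Thus

$$\frac1\varepsilon\int_0^\varepsilon\mu\,dr\le\frac{2C_{t_1}\delta^2+C\lambda}{c\,\delta^{3/2}} .$$

Fix $\delta$ so small that $2C_{t_1}\delta^{1/2}/c\le1/2$ and $2\delta e^{t_1\varepsilon}<1$. For every small $\lambda$ we can then choose $r$ with $\mu\le1$.

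*Step 3: the monotonicity formula.* Keep this $r$ and continue the solution to all $t\in[t_0,t_1]$. We regard the area $A$, the energy $E$ and $\mu=\int\psi$ as functions of $t$. Put

$$W=|k|^2+\mathrm{Ric}(n,n)-\psi H=-2\det k-tH+\mathrm{Ric}(n,n).$$

By (5) and (14), the normal speed $N$ of the family solves

$$-\Delta N+WN+\big(n(\psi)+\psi H\big)N=1.\tag{16}$$

From (15) we get $0<N\le2/t^2$ and $\int|\nabla N|^2\le C$. Since the potential is also at least $\psi/\lambda$, we have $\int\psi N\le\lambda A$.

The bracket in (16) is nonnegative, and $\mu'=\int(n(\psi)+\psi H)N$. Hence $0\le\mu\le1$ on $[t_0,t_1]$. Testing (16) with $1$ and with $N$ gives

$$\int WN=A-\mu',\qquad\int N\ge\int WN^2 .$$

By (3) and (4),

$$\int W\le t^2A-E+4\pi\chi .$$

Now $(tA)'=A-t^2\int N+t\int\psi N$. We insert $N^2=2t^{-2}N-t^{-4}+(N-t^{-2})^2$ and obtain

$$(tA-2\mu)'\le\frac{4\pi\chi-E}{t^2}+e_\lambda(t),\qquad e_\lambda=\lambda tA-t^2\int W(N-t^{-2})^2.\tag{17}$$

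*Step 4: the error term.* We show that $e_\lambda(t)\le t^{-2}$ on $[t_0,t_1]$ for small $\lambda$. Otherwise this fails along a sequence $\lambda\to0$.

After passing to a subsequence, $t$ and $r$ converge, the graphs converge in $C^1$ and weakly in $W^{2,4}$, and $N$ converges in $L^4$. The determinant of the Hessian is weakly continuous, being a divergence. So $H$ and $\det k$ converge weakly in $L^2$ to the corresponding quantities of the limit surface $S$. Dropping the nonnegative Ricci term, we get

$$\limsup e_\lambda\le t^2\int_S(2\det k+tH)(N-t^{-2})^2 .$$

The surface $S$ lies in $\{\theta\le r\}$. It has $H\ge-t$ almost everywhere, with equality on $\{\theta<r\}$. Therefore

$$2\det k+tH=2(\kappa_1+t/2)(\kappa_2+t/2)-t^2/2\le2D_t(k),$$

and the right side vanishes on $\{\theta<r\}$. Almost everywhere on $S\cap O_r$ the two surfaces have the same second fundamental form. As $|N-t^{-2}|\le t^{-2}$, we conclude that

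$$\limsup e_\lambda\le2t^{-2}\int_{O_r}D_{t_1}(k).$$

Consider a normal geodesic of $O$ on which $B=k+t_1/2$ is positive definite at $\theta=r$. Since $k$ is nonincreasing, $B$ is positive definite on $[0,r]$. By (3) and (5),

$$\partial_\theta\log(\det B\,dA)\le\sum_i\Big(\kappa_i-\frac{\kappa_i^2}{\kappa_i+t_1/2}\Big)\le t_1 .$$

So $\int_{O_r}D_{t_1}(k)\le e^{t_1\varepsilon}\delta$. By the choice of $\delta$ we get $\limsup e_\lambda<t^{-2}$, a contradiction.

*Step 5: conclusion.* For every $t_1$ we have found Cauchy surfaces in $I^+(\Sigma)$, indexed by $t\in[t_0,t_1]$, with

$$(tA-2\mu)'\le\frac{8\pi+1-E}{t^2},\qquad0\le\mu\le1 .$$

Together with (8) this gives $tA\le C_2$, where $C_2$ does not depend on $t_1$.

Suppose that $|S|E(S)\ge c_0>0$ for all Cauchy surfaces in $I^+(\Sigma)$. Then $E\ge c_0t/C_2$, and integration yields

$$-2\le C_2+8\pi+1-\frac{c_0}{C_2}\log\frac{t_1}{t_0}.$$

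This is false for large $t_1$. $\square$

## 7 Proof of the theorem

Let the datum lie in $\mathcal G$, and suppose that $M$ has a $C^2$ extension.

Some timelike geodesic leaves $M$. To see this, take a point of $\partial M$ and, in a convex neighbourhood, a point $x_1$ timelike related to it. If $x_1\in M$, join $x_1$ to the boundary point. Otherwise join a point of $M$ close to the boundary point to $x_1$.

Let $x\notin M$ be the first exit point of such a geodesic. Since $\mathcal G$ is invariant under time reversal, we may assume that the geodesic is future directed. By Proposition 2.2, $\ell_*<\infty$.

Choose coordinates $(x^0,y)$ centred at $x$ in which $g(x)$ is the Minkowski metric and the geodesic has tangent $\partial_0$. For small $\varrho$ there is a closed disc $\Omega\subset\{|y|\le\varrho/4\}$ such that $\{-\varrho\}\times\Omega\subset M$, with $\partial_0$ future directed there.

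We claim that each segment $[-\varrho,\varrho]\times\{y\}$, $y\in\Omega$, leaves $M$. For $\xi\in[0,1]$ consider the broken timelike path with vertices $(-\varrho,y)$, $(0,\xi y)$, $(\varrho,y)$. The set of $\xi$ for which it lies in $M$ is open. It is also closed, because all such paths lie in one compact causal diamond of $M$. It does not contain $0$, so it is empty. This proves the claim.

Choose a Cauchy surface $\Sigma_1\subset I^+(\Sigma)$ with $\{-\varrho\}\times\Omega$ in its past. Let $S\subset I^+(\Sigma_1)$ be any Cauchy surface. It meets each of the segments before that segment leaves $M$, so it contains a graph over $\Omega$. On this graph put $\nu=-g(n,\partial_0)$. Then

$$\nu\,dA=\sqrt{|\det g|}\,dy .$$

The curvature is bounded in the chart, so $\int f\,g(p,\partial_0)^2d\omega\le C$. By Proposition 2.3(b), $\int f\,d\omega\ge c$ on $S$. Chebyshev's inequality gives a constant $P$ such that the momenta with $|g(p,\partial_0)|\le P$ contribute at least $c/2$ to the last integral. These momenta range in a fixed compact set of timelike vectors, so they satisfy $|g(p,n)|\ge c'\nu$. Hence $T(n,n)\ge c''\nu^2$ on the graph.

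By the Cauchy–Schwarz inequality,

$$|S|\,E(S)\ge c\int_\Omega\frac{dy}\nu\int_\Omega\nu\,dy\ge c\,|\Omega|^2,$$

with $c>0$ independent of $S$. This contradicts Proposition 2.7, applied with $\Sigma_1$ as the initial surface. So $M$ is inextendible. The assertion on genericity is proved in the next section. $\square$

## 8 Generic initial data

The set $\mathcal G$ is open because $\Sigma$ is compact.

**Lemma 8.1.** *The set $\mathcal G$ is dense in $\mathcal D$.*

*Proof.* Let $(h,k,f_0)\in\mathcal D$, with energy and momentum densities

$$(\rho,\mathsf j)=\int f_0\,(p^0,p^1,p^2)\,dp .$$

Choose an open disc $B$ and a smooth $0\le\eta\le1$ that equals one on $B$ and is supported in $\{\rho>0\}$. Choose a smooth function $u$ on $\Sigma$ whose critical points all lie in $B$, and put $v=-e^{Lu}$.

We replace $h$ by $h_\epsilon=e^{2\epsilon v}h$, keep $k$, and identify orthonormal frames by scaling. Let $(\rho_\epsilon,\mathsf j_\epsilon)$ be the densities that (2) requires for $(h_\epsilon,k)$. At $\epsilon=0$,

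$$\partial_\epsilon\rho_\epsilon=-\Delta v+O(|v|)=\big(L^2|\nabla u|^2+O(L)\big)e^{Lu},\qquad\partial_\epsilon\mathsf j_\epsilon=O(L)e^{Lu}.\tag{18}$$

Split the increment $\Xi=(\rho_\epsilon-\rho,\mathsf j_\epsilon-\mathsf j)$ as $\Xi_1+\Xi_2$, where

$$\Xi_1=(1-\eta)\Xi+\epsilon\eta\,(1,0),\qquad\Xi_2=\eta\big(\Xi-\epsilon\,(1,0)\big).$$

Fix a smooth radial function $\varphi(p)\ge0$, supported in $|p|\le1$, with $\varphi(0)>0$. The density $\varphi\cdot(a_0+a_1p^1+a_2p^2)$ has energy density $c_1a_0$ and momentum density $c_2(a_1,a_2)$, with $c_1,c_2>0$. Choose the coefficients so that it realizes $\Xi_1$. By (18), $a_0>|(a_1,a_2)|$ everywhere if first $L$ is large and then $\epsilon>0$ is small.

On the support of $\eta$ the matrix $\int f_0\,p^\alpha p^\beta\,dp$ is positive definite. So there are smooth coefficients $b_\alpha=O(\epsilon)$, supported there, for which $f_0\,b_\alpha p^\alpha$ realizes $\Xi_2$. For small $\epsilon$ the function

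$$f_\epsilon=f_0\,(1+b_\alpha p^\alpha)+\varphi\cdot(a_0+a_1p^1+a_2p^2)$$

is nonnegative, and it is positive at $p=0$. Thus $(h_\epsilon,k,f_\epsilon)\in\mathcal G$, and these data converge to $(h,k,f_0)$. $\square$

## Appendix

**Lemma A.1.** *Suppose a Cauchy surface $S$ has slabs of all heights less than $\tau<\infty$, and $k$ is bounded on their union. Then $S$ has a slab of height greater than $\tau$.*

*Proof.* We measure vectors with the Riemannian metric $d\theta^2+h_\theta$. If $X$ is parallel along a causal curve $\gamma$ parametrized by $\theta$, then $\frac d{d\theta}g(X,\partial_\theta)=k(\gamma',X)$. So parallel transport along causal curves changes norms by a bounded factor. In particular the momenta on the support of $f$ are bounded. The metrics $h_\theta$ are uniformly equivalent.

Let $\mathcal F$ be the bundle of future-oriented orthonormal frames over $[0,\tau)\times S$, and $\mathcal F_R$ the subset of frames of norm at most $R$. The bundle is parallelized by the standard horizontal fields $Y_0,Y_1,Y_2$ and the generators $Y_3,Y_4,Y_5$ of the Lorentz group. In $[Y_i,Y_j]=c_{ij}^lY_l$ the coefficients are constants or frame components of the curvature. By (1), the latter are linear combinations of

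$$T^{\alpha\beta}(u)=\int\hat f(u,p)\,p^\alpha p^\beta\,d\omega .$$

Here $\hat f(u,p)$ is the value of $f$ at the vector with components $p$ in the frame $u$. The Vlasov equation reads $p^\alpha Y_\alpha\hat f=0$, with $\alpha=0,1,2$ and $p$ a parameter. Over $\mathcal F_R$ only a compact set of $p$ occurs.

We show by induction on $|I|$ that $Y^I\hat f$ is bounded over every $\mathcal F_R$. Commuting gives

$$p^\alpha Y_\alpha(Y^I\hat f)=[p^\alpha Y_\alpha,Y^I]\hat f .$$

The right side is linear in derivatives of $\hat f$ of order at most $|I|$. Its coefficients contain derivatives of $T$ of order at most $|I|-1$, which are bounded by the induction hypothesis. The integral curve of $p^\alpha Y_\alpha$ through a point of $\mathcal F_R$ is a geodesic with a parallel frame. It reaches $\theta=0$ in bounded time and stays in some $\mathcal F_{R'}$. Gronwall's lemma completes the induction. Derivatives in $p$ are included, since $\hat f(uA,p)=\hat f(u,Ap)$ for Lorentz transformations $A$.

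Over a chart of $S$, transport a frame adapted to $S$ along the normal geodesics. This gives a section $u(\theta,y)$ with $\partial_\theta u=Y_0$ and $\partial_iu=\xi_i^lY_l$. Because the coordinate fields commute,

$$\partial_\theta\xi_i^l=-(c_{0j}^l\circ u)\,\xi_i^j .$$

A $y$-derivative of order $q$ of $c_{0j}^l\circ u$ contains derivatives of $\xi$ of order at most $q-1$. A second induction therefore bounds all derivatives of $\xi$ and of $\hat f(u(\theta,y),p)$. Since $h_{ij}=\xi_i^1\xi_j^1+\xi_i^2\xi_j^2$, the solution extends smoothly to $\theta=\tau$.

The limiting data satisfy (2). Develop them locally, write the development in Gaussian coordinates, and attach it at $\theta=\tau$. The result is smooth, because (5) and the Vlasov equation determine all $\theta$-derivatives from the data. Together with a collar in the past of $S$, it is a globally hyperbolic development of the data on $S$. It therefore embeds in $M$. $\square$
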